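\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}\newcommand{\s}{\mathfrak s}\newcommand{\kk}{\mathfrak k}
\newcommand{\z}{\mathfrak z}\newcommand{\h}{\mathfrak h}\newcommand{\lf}{\mathfrak l}
\newcommand{\cf}{\mathfrak c}\newcommand{\uf}{\mathfrak u}\newcommand{\spl}{\mathfrak{sl}}
\newcommand{\dif}{\mathrm d}\newcommand{\Lie}{\mathcal L}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\ad}{ad}
\newcommand{\head}[1]{\medskip\noindent\underline{\textbf{#1}}\medskip}
\newcommand{\step}[1]{\smallskip\noindent\underline{Step #1}:}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}

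\title{The Poisson linearization problem for semisimple Lie algebras\\[1ex]
\Large A criterion in arbitrary real rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give necessary and sufficient conditions for a smooth Poisson structure to be linearizable at a zero with semisimple isotropy Lie algebra, of any real rank. The rank of the Poisson structure must not exceed that of its linear part, and a maximal compact subgroup must act with a moment map that satisfies a formal parity condition at the points of transverse type $\spl_2(\R)$.

For complex semisimple Lie algebras, and for $\spl_{2n+1}(\R)$, the rank condition alone is sufficient. Among the semisimple Lie algebras without Hermitian ideals, we find all those with this property.
\end{abstract}

\section*{Introduction}

Let $\pi$ be a smooth Poisson structure on a manifold $M$. The Poisson bracket makes the kernel $\g_x\subset T^*_xM$ of $\pi_x$ into a Lie algebra, the \textbf{isotropy Lie algebra} at $x$. Weinstein's splitting theorem \cite{W83} reduces local questions about $\pi$ to the case $\pi_x=0$. One then calls $\pi$ \textbf{linearizable} at $x$ if its germ is isomorphic to the germ at the origin of the linear Poisson structure on $\g_x^*$.

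\head{The linearization problem}

Let $0$ be a zero of $\pi$ whose isotropy Lie algebra $\g$ is semisimple. Then $\pi$ can be linearized formally \cite{W83}, and analytically if it is analytic \cite{C84}. What is known in the smooth category depends on the real rank of $\g$.
\begin{itemize}
\item \emph{Real rank $0$.} Conn proved that $\pi$ is always linearizable \cite{C85}. Crainic and Fernandes gave a geometric proof \cite{CF}.
\item \emph{Real rank $1$.} Non-linearizable structures exist for $\spl_2(\R)$ \cite{W83}, and whenever the maximal compact subalgebra has a center \cite[Theorem 4.3.2]{DZ}. M\u{a}rcu\c{t} and Zeiser proved that for $\spl_2(\C)$ there are none \cite{MZ1,MZ2}.
\item \emph{Real rank $\geq 2$.} Weinstein constructed non-linearizable structures for every such $\g$, using perturbations that raise the rank of $\pi$ \cite{W87}.
\end{itemize}
So for most $\g$ some Poisson structures are linearizable and others are not, and the problem is to tell them apart. We solve this problem by a criterion that holds for every semisimple $\g$.

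\head{The criterion}

Fix a Cartan decomposition $\g=\kk\oplus\mathfrak p$, and let $K$ be the connected subgroup of the adjoint group with Lie algebra $\kk$. A \textbf{moment map} for $\pi$ is a Lie algebra homomorphism $a\mapsto\mu_a$ from $\kk$ to the germs of functions vanishing at $0$, such that $\dif_0\mu_a=a$ and the Hamiltonian vector fields $X_{\mu_a}$ generate an action of $K$. If $\kk$ is semisimple, that is, if $\g$ has no Hermitian ideal, then a moment map always exists. Indeed, by the Levi decomposition theorem of Monnier and Zung \cite[Theorem 1.1]{MoZ}, there are smooth coordinates in which the linear functions from $\kk$ have the same Hamiltonian vector fields for $\pi$ as for its linear part.

Let $M^a$ denote the zero set of $X_{\mu_a}$. We call $x$ an \textbf{$\spl_2$-point} if $\g_x$ is the direct sum of $\spl_2(\R)$ and an abelian Lie algebra. A function $g$ is \textbf{odd} at $x\in M^a$ if the Taylor series of $g^2|_{M^a}$ at $x$ is the restriction of a formal Casimir function at $x$.

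\begin{definition*}
A moment map is \textbf{balanced} if for each $a\in\kk$ there is $\delta>0$ such that $\mu_a$ is odd at every $\spl_2$-point $x\in M^a$ with
\[|x|<\delta\qquad\text{and}\qquad\dist\big(\dif_x\mu_a,[\g_x,\g_x]\big)<\delta .\]
\end{definition*}

The coordinates used to measure these quantities play no role. To see what the condition means, suppose that the transverse structure at $x$ is linear, with Casimirs $C=u^2-v_1^2-v_2^2$ and $w$, and that $\mu_a=u+f(C,w)$. Then $\mu_a$ is odd if and only if the Taylor series of $f$ vanishes. In other words, up to flat terms, $\mu_a$ must take opposite values at the two vertices of each two-sheeted hyperboloid.

\begin{theorem}\label{T1}
Let $\pi$ be a smooth Poisson structure with semisimple isotropy Lie algebra $\g$ at the zero $0$. Then $\pi$ is linearizable at $0$ if and only if
\begin{itemize}
\item[\rm(R)] $\rank\pi\leq\dim\g-\rank\g$ in a neighborhood of $0$, and
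\item[\rm(B)] $\pi$ has a balanced moment map.
\end{itemize}
If $\kk$ is semisimple and $\pi$ is linearizable, then every moment map is balanced.
\end{theorem}

Here $\rank\g$ is the real dimension of a Cartan subalgebra, so the bound in (R) is the dimension of the regular coadjoint orbits. For many Lie algebras, the phenomenon found in \cite{W87} is the only obstruction.

\begin{theorem}\label{T2}
Let $\g$ be semisimple with $\kk$ semisimple. Condition {\rm(R)} implies linearizability for all $\pi$ with isotropy Lie algebra $\g$ if and only if each simple ideal of $\g$ is compact, or complex, or one of
\[\spl_n(\mathbb H),\qquad \mathfrak{so}(2n+1,1),\qquad \mathfrak e_{6(-26)},\qquad \spl_{2n+1}(\R).\]
\end{theorem}

For these Lie algebras, $\pi$ is therefore smoothly linearizable as soon as its symplectic foliation is topologically linearizable. This applies to $\spl_n(\C)$ for all $n$. For $\spl_n(\R)$, $n\geq3$, condition (R) suffices exactly when $n$ is odd.

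In the complex case the whole obstruction is a single tensor. Let $T\subset K$ be a maximal torus. Its fixed point set $M^T$ has dimension $\rank\g$ and inherits a Poisson structure $\pi^T$.

\begin{theorem}\label{T3}
Let $\g$ be complex semisimple or, more generally, semisimple with a single conjugacy class of Cartan subalgebras. Then $\pi$ is linearizable if and only if $\pi^T$ vanishes near $0$.
\end{theorem}

For $\spl_2(\C)$, the manifold $M^T$ is a surface, and the moment map of $T$ is a Casimir of $\pi^T$ without critical points. Hence $\pi^T=0$, and we recover the main theorem of \cite{MZ1,MZ2}.

\head{The method}

Three ideas come from \cite{MZ1}: the division into a formal and a flat problem, the skeleton of normal elements, and the gradient flow towards it. In higher rank the skeleton is singular away from the origin. We do not construct homotopy operators. Instead we solve a single cohomological equation, for the nonlinear structure itself, in three stages:
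\begin{enumerate}
\item[I.] near each nonzero point of the skeleton, by induction on centralizers, as in Harish-Chandra's method of descent;
\item[II.] on a cone around the skeleton, by gluing with Casimir functions over all scales;
\item[III.] outside this cone, by integrating along the flow, as in Sternberg's work on contractions \cite{S}.
\end{enumerate}
Moser's path method then finishes the proof, as in \cite{CF}. The Nash--Moser method enters only through \cite{MoZ}.

\begin{remark*}\rm
If $\g$ has Hermitian ideals, the existence of a moment map is part of condition (B), and we do not reduce it to simpler invariants. We also do not classify the non-linearizable germs.
\end{remark*}

\section{The setting and the inductive statement}

In Subsections \ref{ss:nf} and \ref{ss:sk} we set up a class of Poisson germs that is closed under passing to slices. In Subsection \ref{ss:st} we state the result to be proved by induction. In Subsection \ref{ss:lin} we check that the linear moment map is balanced. Our reference for Lie theory is \cite{Kn}.

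\subsection{Normal forms}\label{ss:nf}

A \textbf{pair} $(\s,K)$ consists of a real semisimple Lie algebra $\s=\kk\oplus\mathfrak p$, possibly zero, with Cartan involution $\theta$, and a compact group $K$ of automorphisms of $\s$ with Lie algebra $\kk$. We require the elements of $K$ to commute with $\theta$ and to be inner on $\s\otimes\C$, but $K$ may be disconnected. We denote by $T$ a maximal torus of $K$; its fixed set $\s^T$ is a Cartan subalgebra. Fix a symmetric bilinear form $\kappa$, invariant under $\s$, $K$ and $\theta$, such that $\langle x,y\rangle=-\kappa(x,\theta y)$ is positive definite.

Let $\z$ be a vector space with the trivial $K$-action, and put
\[M=\s\times\z\ni(y,w),\qquad Z=\{0\}\times\z,\qquad m_\eps(y,w)=(\eps y,w).\]
For $a\in\s$ let $y_a=\kappa(a,y)$. The linear Poisson structure $\pi_0$ has $\{y_a,y_b\}=y_{[a,b]}$, and the coordinates $w$ are Casimirs. The Hamiltonian vector field of $y_a$ is $[y,a]$. The maximal rank of $\pi_0$ is
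\[2d:=\dim\s-\rank\s .\]

A \textbf{$K$-germ} is a germ at $0\in M$ of a $K$-invariant Poisson structure $\pi$ that vanishes at $0$ and has linear part $\pi_0$. Its moment maps are required to be equivariant and to generate the given action. We say that $\pi$ is in \textbf{normal form} if $(y_a)_{a\in\kk}$ is a moment map. A structure with a moment map $\mu$, as in the introduction, can be put in normal form with $\z=0$: linearize the $K$-action by Bochner's theorem, and then use $\mu_a$ as a coordinate in place of $y_a$.

A multivector field is \textbf{relative} if it is $K$-invariant and is annihilated by contraction with $\dif y_a$ for all $a\in\kk$. If $\pi$ is in normal form, then $\pi-\pi_0$ is relative, and the relative fields form a subcomplex of the Poisson complex.

\subsection{The skeleton}\label{ss:sk}

The \textbf{skeleton} is the cone
\[\Lambda=\{y\in\s\mid[y,\theta y]=0\}.\]
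It is the union of the $\theta$-stable Cartan subalgebras, of which there are finitely many up to $K$-conjugacy. For $\eta\in\Lambda$ we write
\[\lf=\s'\oplus\cf,\qquad \s'=[\lf,\lf],\]
for the centralizer of $\eta$, with center $\cf$. The stabilizer $K_\eta$ lies in the centralizer of $\eta$ in the complex adjoint group, which is connected. So $K_\eta$ acts trivially on $\cf$, and its image $K'$ in $\mathrm{Aut}(\s')$ gives a pair $(\s',K')$, with $\kk'=\kk\cap\s'$. If $\eta\neq0$, then $\dim\s'<\dim\s$.

We call $(\s,K)$ \textbf{period-free} if, for every $\eta\in\Lambda$, the group $K_\eta$ fixes no nonzero vector of $\kk'$.

\begin{lemma}\label{L:pf}
If $(\s,K)$ is period-free, so is $(\s',K')$. If all Cartan subalgebras of $\s$ are conjugate, the same holds for $\s'$, and $(\s,K)$ is period-free.
\end{lemma}
\begin{proof}
Let $y$ lie in the skeleton of $\s'$ and let $t\neq0$ be small. Then $\eta+ty\in\Lambda$, its centralizer is that of $y$ in $\lf$, and its stabilizer is $(K_\eta)_y$. This proves the first claim.

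Cartan subalgebras of $\s'$ give Cartan subalgebras of $\s$ by adding $\cf$. If the latter are all conjugate, then the split parts of the former all have the same dimension, so they are conjugate too. In particular $\s'$ has no Hermitian ideal, and $\kk'$ is semisimple.
\end{proof}

\subsection{The statement}\label{ss:st}

\begin{theorem}\label{T4}
Let $\pi$ be a $K$-germ in normal form. Assume one of the following:
\begin{enumerate}[\rm(a)]
\item $\rank\pi\leq2d$ near $0$, and the moment map $(y_a)$ is balanced;
\item $\rank\pi\leq2d$ near $0$, and $(\s,K)$ is period-free;
\item $\rank\pi\leq2d$ on $M^T$ near $0$, and all Cartan subalgebras of $\s$ are conjugate.
\end{enumerate}
Then there is a $K$-equivariant germ of a diffeomorphism $\varphi$, tangent to the identity at $0$, such that $\varphi_*\pi=\pi_0$ and $y_a\circ\varphi=y_a$ for all $a\in\kk$.
\end{theorem}

The proof is by induction on $\dim\s$ and occupies Sections \ref{S:formal} and \ref{S:flat}. For $\s=0$, each hypothesis says that $\pi=0$.

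\subsection{The linear moment map}\label{ss:lin}

\begin{lemma}\label{L:lin}
The moment map $(y_a)$ of $\pi_0$ is balanced.
\end{lemma}
\begin{proof}
Let $a\neq0$ and let $x=(y,w)\in M^a$ be an $\spl_2$-point. The centralizer $\s^y$ is the sum of $\uf\simeq\spl_2(\R)$ and its center. Write $a=a'+a''$ accordingly.

\step1 If $\dist(a,\uf)$ is small enough in terms of $a$, then $a''=0$. Indeed, $\uf$ acts with trace zero on each generalized eigenspace of $\ad a''$. So for any $b\in\uf$, the corresponding eigenvalue $\lambda$ is the mean of the eigenvalues of $\ad(a-b)$ on that space. Taking $b=0$ shows that $\lambda$ lies in a finite set depending only on $a$. Taking $b$ close to $a$ shows that $\lambda$ is small. Hence $a''$ is nilpotent. As $a$ is semisimple, $-a''$ is the nilpotent part of $a'$. It therefore lies in $\uf$, and being central it is zero.

\step2 Let $V$ be a $\uf$-invariant complement of $[\s,y]$ in $\s$. Near $x$, the submanifold $N=(y+V)\times\z$ is a Poisson transversal, on which the functions $y_b$, $b\in\uf$, generate the action of $\uf$. As a $\uf$-module, $V\simeq(\s^y)^*$ is the sum of $\uf^*$ and a trivial module, and these functions give the projection to $\uf^*$. Hence the quadratic invariant of $\uf$ defines a Casimir on $N$, and we may normalize it to equal $y_a^2$ on $N^a$. By the splitting theorem it extends to a Casimir $F$ near $x$. Near $x$, the space $M^a=\s^a\times\z$ is swept out from $N^a$ by the Hamiltonian flows of the $y_b$ with $b\in\s^a$. These flows preserve $F$ and $y_a$, so $F=y_a^2$ on $M^a$.
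\end{proof}

\section{The formal part}\label{S:formal}

In this section we reduce Theorem \ref{T4} to the case where $\pi-\pi_0$ is flat along $Z$. In Subsection \ref{ss:fl} we use the rank condition to linearize $\pi$ formally. In Subsection \ref{ss:sl} we introduce the slices, and in Subsection \ref{ss:mm} we linearize the moment map.

\subsection{Formal linearization along the zeros}\label{ss:fl}

\begin{lemma}\label{L:formal}
Let $\pi$ be a $K$-germ with $\rank\pi\leq2d$ on $M^T$. After an equivariant change of coordinates, tangent to the identity at $0$, the difference $\pi-\pi_0$ is flat along $Z$.
\end{lemma}
\begin{proof}
\step1 We find the zeros. Regard $\pi(x)$ as a 2-cochain of the Lie algebra $\s\oplus\z^*$. By Whitehead's lemmas, the space of 2-cocycles is $\pi_0(\s)\oplus\wedge^2\z$. Choose a $K$-invariant complement $Q\supset\wedge^2\z$ of $\pi_0(\s)$ in the space of 2-cochains. Define $u:M\to\s$ by $\pi(x)-\pi_0(u(x))\in Q$. This map is equivariant and $u=y+O(|x|^2)$. So $\{u=0\}$ is an invariant graph over $\z$, and is fixed pointwise by $K$.

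We claim that $\pi$ vanishes on $\{u=0\}$ near $0$. If not, there are points $p_n\to0$ in this set with $t_n=|\pi(p_n)|\neq0$ and $\pi(p_n)/t_n\to\beta\in Q\setminus\{0\}$. Divide the Jacobi identity $\sum_{\rm cycl}\sum_l\pi^{il}\partial_l\pi^{jk}=0$ at $p_n$ by $t_n$. In the limit we see that $\beta$ is a cocycle, so $\beta\in\wedge^2\z$. For a regular element $\eta\in\s^T$, the points $p_n+t_n\eta$ lie in $M^T$, and
\[t_n^{-1}\pi(p_n+t_n\eta)\longrightarrow\pi_0(\eta)+\beta .\]
The limit has rank greater than $2d$, a contradiction. Using $u$ in place of $y$, we may assume that $\pi|_Z=0$.

\step2 We normalize the first jet. For $p\in Z$, the conormal space of $Z$ contains $[\g_p,\g_p]$. It is thus an ideal of $\g_p$, with a $K$-invariant bracket close to that of $\s$. Since $H^2(\s,\s)=0$, the rigidity argument of \cite{NR}, applied to invariant cochains, shows that all such brackets lie in one orbit of the group of equivariant linear maps. A local section of the orbit map identifies the ideals with $\s$, smoothly in $p$. The complementary ideal is the center of $\g_p$. So an equivariant change $(y,w)\mapsto(A(w)y,\,w+B(w)y)$, with $A(0)=\mathrm{id}$ and $B(0)=0$, gives $\pi=\pi_0+O(|y|^2)$.

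\step3 Suppose that $\pi=\pi_0+R_m+O(|y|^{m+1})$, where $m\geq2$ and the coefficients of $R_m$ are homogeneous of degree $m$ in $y$. By the Jacobi identity, $R_m$ is a 2-cocycle of $\s\oplus\z^*$ with values in $S^m\s$, depending smoothly on $w$. By Whitehead's lemmas and averaging, $R_m=[\pi_0,X_m]+F_m$. Here $X_m$ is $K$-invariant of degree $m$, and $F_m(w)\in\wedge^2\z\otimes(S^m\s)^{\s}$. The flow of $X_m$ removes the first summand. After this,
\[\wedge^{d+1}\pi=(d+1)\,(\wedge^d\pi_0)\wedge F_m+O(|y|^{d+m+1}).\]
The left side vanishes on $M^T$, so $F_m$ vanishes on $\s^T\times\z$. An invariant polynomial that vanishes on a Cartan subalgebra is zero, so $F_m=0$.

Iterating gives a formal change of coordinates along a fixed neighborhood of $0$ in $Z$. Borel's lemma and averaging realize it by a smooth equivariant one.
\end{proof}

\subsection{Rescaling and slices}\label{ss:sl}

Let $\pi$ be a $K$-germ with $\pi-\pi_0$ flat along $Z$. The family
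\[\pi_\eps=\eps\,m_\eps^*\pi\]
defines a smooth Poisson structure $\tilde\pi$ near $\s\times\{0\}\times\{0\}$ in $M\times\R$, with Casimir $\eps$. The difference $\tilde\pi-\pi_0$ is flat along $\eps=0$.

For $\eta\in\Lambda$, consider the \textbf{slice}
\[N=(\eta+\lf)\times\z\times\R,\qquad\text{with base point } o=(\eta,0,0).\]
Near $o$ it is a Poisson transversal for $\tilde\pi$, so it carries a Poisson structure $\pi_N$. There is an embedding of Lie algebroids
\[j:T^*N\hookrightarrow T^*(M\times\R),\]
which is right inverse to restriction and has image $\{\alpha\mid\tilde\pi^\sharp\alpha\in TN\}$. It identifies the isotropy Lie algebras. Casimirs restrict to Casimirs, and a Hamiltonian vector field $X_f$ tangent to $N$ restricts to $X_{f|_N}$.

Taking $o$ as the origin, we write $N=\s'\times\z'$ with $\z'=\cf\times\z\times\R$. Then $\pi_N$ is a $K'$-germ, and it differs from its linear part by a term flat along $\eps=0$. Since $\rank\pi_N=\rank\tilde\pi-\operatorname{codim}N$, we have
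\begin{equation}\label{E:rank}
\rank\tilde\pi\leq2d\ \text{ at a point of }N\quad\Longrightarrow\quad\rank\pi_N\leq\dim\s'-\rank\s'\ \text{ there.}
\end{equation}

\begin{lemma}\label{L:transfer}
Let $\mu$ be a balanced moment map for $\pi$, and let $a\in\kk'$. There is $\delta>0$ such that $\mu_a\circ m_\eps$ is odd for $\pi_N$ at every $\spl_2$-point $\tilde x\in N^a$ with
\[\eps\neq0,\qquad|\tilde x-o|<\delta,\qquad\dist\big(\dif y_a,[\g_{\tilde x},\g_{\tilde x}]\big)<\delta .\]
\end{lemma}
\begin{proof}
Let $x\in M^a$ be the image of $\tilde x$ under $m_\eps$, so $|x|=O(\delta)$. Over $\eps\neq0$, the maps $m_\eps$ identify $\tilde\pi$ with $\eps\pi$ on $M\times\R$. Hence $\g_{\tilde x}\simeq\g_x\oplus\R$, and $x$ is an $\spl_2$-point.

The map $j$ is smooth, and $j(\dif y_a)=\dif y_a$ along $\eps=0$. So $j[\g_{\tilde x},\g_{\tilde x}]$ contains a covector $\dif y_a+O(\delta)$. Drop its $\dif\eps$-component, transport it by $m_\eps$, and multiply it by $\eps$. This leaves the $\dif y$-components unchanged and multiplies the $\dif w$-components by $\eps$. Thus $[\g_x,\g_x]$ contains a covector $\dif y_a+O(\delta)=\dif_x\mu_a+O(\delta)$. For small $\delta$, it follows that $\mu_a$ is odd at $x$. Pull back the resulting formal Casimir by $m_\eps$ and restrict it to $N$.
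\end{proof}

\subsection{The moment map}\label{ss:mm}

\begin{proposition}\label{P:flat}
It suffices to prove Theorem \ref{T4} when $\pi-\pi_0$ is flat along $Z$.
\end{proposition}
\begin{proof}
Apply Lemma \ref{L:formal}, and let $\mu$ be the given moment map in the new coordinates. We show that $\mu_a-y_a$ is flat along $Z$ near $0$. Using $\mu_a$ in place of $y_a$ then restores the normal form and keeps $\pi-\pi_0$ flat.

Since $\pi^\sharp\dif\mu_a=\pi_0^\sharp\dif y_a$, the Taylor series $f_a=\sum_mf_{a,m}(y,w)$ of $\mu_a-y_a$ along $Z$ is a formal Casimir of $\pi_0$. So each $f_{a,m}$ is an invariant polynomial in $y$, and is fixed by $K$. By equivariance, $f_a$ depends only on the projection of $a$ to $\kk^K$. Under (b) or (c) we have $\kk^K=0$, and we are done.

Assume (a). The center of $\kk$ has one generator for each Hermitian ideal of $\s$. Choose such an ideal, a $\theta$-stable Cartan subalgebra $\h\subset\s$ that meets it in a compact Cartan subalgebra, and a noncompact root $\alpha$ of the ideal. For generic $\eta\in\ker\alpha\subset\h$ we have $\s'\simeq\spl_2(\R)$. Let $a$ span $\kk'$. Then $a$ is dual to a multiple of $\alpha$, so it has a nonzero component along the central generator. It therefore suffices to prove that $f_a=0$.

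Fix a small $w$, and apply Lemma \ref{L:formal} to $\pi_N$ at the point $(\eta,w,0)$, with the circle generated by $a$. This is allowed by \eqref{E:rank}. We obtain equivariant coordinates $(y',w')$ in which $\pi_N$ is linear up to terms flat along $Z'=\{y'=0\}$. The points of $Z'$ are $\spl_2$-points in $N^a$, and their derived algebras are the conormal spaces of $Z'$. At $(\eta,w,0)$ this space contains $\dif y_a$. So by Lemma \ref{L:transfer}, the function $g=\mu_a\circ m_\eps$ is odd at the nearby points of $Z'$ with $\eps\neq0$. These points are dense in $Z'$.

At a point of $Z'$, oddness means that the Taylor series of $g^2$, in the coordinates $(y'_a,w')$ of $N^a$, is even in $y'_a$. This is a closed condition, so $g$ is odd at $(\eta,w,0)$. At that point the Taylor series of $\pi_N$ is linear in the original coordinates as well. Hence the Taylor series of $g^2$ on $N^a=\h\times\z\times\R$ is even in $y_a$. The series of $g$ is
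\[\eps y_a+\sum\nolimits_m\eps^mf_{a,m}(y,w),\]
and the sum is even in $y_a$, by invariance under the reflection in $\alpha$. So the product of the two terms vanishes. Thus each polynomial $f_{a,m}(\cdot,w)|_\h$ is flat at $\eta$, and so $f_{a,m}(\cdot,w)=0$.
\end{proof}

\section{The flat part}\label{S:flat}

Throughout this section, $\pi$ satisfies the hypotheses of Theorem \ref{T4}, $\pi-\pi_0$ is flat along $Z$, and the theorem is assumed for all Lie algebras of smaller dimension. In Subsection \ref{ss:eq} we reduce the theorem to a cohomological equation. The next three subsections carry out stages I--III of the introduction.

\subsection{The cohomological equation}\label{ss:eq}

Let $\dif_\pi$ be the differential of the cotangent Lie algebroid, so that $\dif_\pi Y=-\Lie_Y\pi$ for a vector field $Y$. Let $E$ be the Euler vector field in the variable $y$. The bivector field
\[\gamma=\pi+\Lie_E\pi=(1+\Lie_E)(\pi-\pi_0)\]
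is a relative cocycle, flat along $Z$. Moreover $\partial_\eps\pi_\eps=m_\eps^*\gamma=:\gamma_\eps$.

\begin{proposition}\label{P:exact}
Near $0$ we have $\gamma=\dif_\pi Y$, for a relative vector field $Y$ that is flat along $Z$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T4}]
The family $Y_t=t^{-1}m_t^*Y$ is smooth for $t\in[0,1]$, relative, and flat along $Z$. It satisfies $\partial_t\pi_t=-\Lie_{Y_t}\pi_t$. Its flow $\psi_t$ is defined near $0$, and $\psi_t^*\pi_t=\pi_0$. Take $\varphi=\psi_1^{-1}$.
\end{proof}

To prove the proposition we use the Cartan formula twice. A 1-form $\sigma$ generates a flow $\Phi_t$ of automorphisms of the Lie algebroid $T^*M$, covering the flow of $\pi^\sharp\sigma$. For a cocycle $\beta$,
\begin{equation}\label{E:cartan}
\Phi_t^*\beta-\beta=\dif_\pi\int_0^t\Phi_s^*\,i_\sigma\beta\,\dif s .
\end{equation}
If $\sigma$ is $K$-invariant, then $\Phi_t$ commutes with $K$. It also fixes the sections $\dif y_a$ for $a\in\kk$, because $[\dif y_a,\sigma]_\pi=\Lie_{X_{y_a}}\sigma=0$. So the integrand is relative when $\beta$ is.

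\subsection{Primitives near the skeleton}

Let $p_1,\dots,p_k$ generate the invariant polynomials on $\s$. For $\eta\in\Lambda$ put
\[F(y)=\sum\nolimits_i\big(p_i(y)-p_i(\eta)\big)^2 .\]
This function has finitely many zeros on each Cartan subalgebra, so its zeros on $\Lambda$ form finitely many $K$-orbits.

\begin{lemma}\label{L:local}
Let $\eta\in\Lambda\setminus\{0\}$. On a $K$-invariant neighborhood of $(\eta,0,0)$ in $M\times\R$ there are:
\begin{enumerate}[\rm(1)]
\item a smooth family of relative vector fields $Y_\eps$, flat along $\eps=0$, with $\dif_{\pi_\eps}Y_\eps=\gamma_\eps$;
\item a smooth family of $K$-invariant Casimirs $F_\eps$ of $\pi_\eps$, with $F_0=F$.
\end{enumerate}
\end{lemma}
\begin{proof}
\step1 We linearize the slice. The $K'$-germ $\pi_N$ is in normal form, and it inherits the hypothesis satisfied by $\pi$:
\begin{itemize}
\item For (b), use \eqref{E:rank} and Lemma \ref{L:pf}.
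\item For (c), we may assume after conjugation that $\eta\in\s^T$. Then $T$ maps onto a maximal torus of $K'$, and the same two facts apply.
\item For (a), use \eqref{E:rank}. Oddness of $y_a$ at points with $\eps\neq0$ follows from Lemma \ref{L:transfer}, since $y_a\circ m_\eps=\eps y_a$. At points with $\eps=0$ the Taylor series of $\pi_N$ is linear, and Lemma \ref{L:lin} applies.
\end{itemize}
By induction, $\pi_N$ has a linearization $\varphi$ as in Theorem \ref{T4}.

The coordinates $\eps$ and $y_b$, for $b\in\kk\cap\cf$, are Casimirs of $\pi_N$. We may therefore replace the corresponding components of $\varphi$ by these coordinates. Then $\varphi$ becomes a family of $K_\eta$-equivariant maps $\varphi_\eps$ that preserve $y_b$ for all $b\in\kk_\eta$. They carry the level structures $\pi_{N,\eps}$ to the linear structure $\pi_{N,0}$. Composing with $\varphi_0^{-1}$, we may assume that $\varphi_0=\mathrm{id}$.

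\step2 We solve the equation on the slice. Call a multivector field on $N$ relative if it is $K_\eta$-invariant and annihilated by $\dif\eps$ and by $\dif y_b$ for $b\in\kk_\eta$. In adapted coordinates $\pi_{N,\eps}$ is a Schur complement of $\pi_\eps$. Differentiating this expression gives
\[j^*\gamma_\eps=\partial_\eps\pi_{N,\eps}.\]
Differentiating $\pi_{N,\eps}=\varphi_\eps^*\pi_{N,0}$ now gives a relative primitive $\varphi_\eps^*V_\eps$ of $j^*\gamma_\eps$.

The family $\dif_{\pi_{N,0}}V_\eps=(\varphi_\eps)_*j^*\gamma_\eps$ is flat along $\eps=0$. So the Taylor coefficients $V^{(n)}$ of $V_\eps$ in $\eps$ are relative Poisson vector fields of $\pi_{N,0}$. On a relatively compact neighborhood of the base point, form a Borel sum $\sum_n\vartheta(\eps/\delta_n)\eps^nV^{(n)}$, with $\vartheta$ a cutoff function and $\delta_n\to0$ fast enough. It is a relative Poisson vector field for each $\eps$. Subtracting it from $V_\eps$, we obtain a relative primitive $Y^N$ of $j^*\gamma_\eps$ that is flat along $\eps=0$. We also have the $K_\eta$-invariant Casimir $F^N=F\circ\varphi_\eps$ of $\pi_N$.

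\step3 We extend from the slice. After shrinking $N$, the set $P=K\cdot N\simeq K\times_{K_\eta}N$ is a submanifold transverse to the leaves of $\tilde\pi$. Consider the Lie subalgebroid $A_P=(\tilde\pi^\sharp)^{-1}(TP)$. Along $N$,
\[A_P=j(T^*N)+\dif y_{\kk},\qquad j(T^*N)\cap\dif y_{\kk}=\dif y_{\kk_\eta}.\]
So $j^*$ is an isomorphism from the complex of invariant cochains of $A_P$ annihilated by $\dif y_\kk$ and $\dif\eps$ to the relative complex of $N$. We regard $Y^N$ and $F^N$ as cochains of $A_P$. Then $\gamma_\eps|_{A_P}=\dif Y^N$ and $\dif F^N=0$.

We now use the normal form for transversals of Bursztyn, Lima and Meinrenken \cite[Sections 3 and 4]{BLM}. It provides a $K$-invariant 1-form $\sigma$, vanishing along $P$, such that $-\tilde\pi^\sharp\sigma$ is Euler-like along $P$. Near $P$, the flow $\Phi_t$ of $\sigma$ is a smooth function of $\lambda=e^{-t}\in[0,1]$, and its value at $\lambda=0$ is a Lie algebroid retraction $\rho$ onto $A_P$. The flow preserves $\eps$ and fixes $\dif\eps$. By \eqref{E:cartan}, the family
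\[Y_\eps=\rho^*Y^N-\int_0^\infty\Phi_t^*\,i_\sigma\gamma_\eps\,\dif t\]
is a relative primitive of $\gamma_\eps$. The integral is smooth: $\dif t=-\dif\lambda/\lambda$, and the integrand vanishes at $\lambda=0$ because $\sigma|_P=0$. Both terms are flat along $\eps=0$.

Finally, put $F_\eps=\rho^*F^N$. Since $F$ is a $K$-invariant Casimir of $\pi_0$ and $\varphi_0=\mathrm{id}$, we have $F_0=F$.
\end{proof}

\subsection{Gluing over all scales}

For $y\neq0$ define
\[r=|y|,\qquad\nu=[y,\theta y]\in\mathfrak p,\qquad q=|\nu|^2/r^4 .\]
The sets $\{q<\tau\}$ are $K$-invariant conical neighborhoods of $\Lambda\setminus\{0\}$.

\begin{lemma}\label{L:cone}
There are $\tau>0$ and a relative vector field $Y'$ near $0$, flat along $Z$, such that $\gamma-\dif_\pi Y'$ vanishes on $\{q<\tau\}$.
\end{lemma}
\begin{proof}
\step1 We glue at unit scale. Let $\eta\in\Lambda$ with $1\leq|\eta|\leq2$. Choose a $K$-invariant open set $\Omega\ni\eta$ with closure in $\{1/2<r<4\}$, such that the objects of Lemma \ref{L:local} are defined near $\overline\Omega\times\{0\}\times\{0\}$, and such that $F\geq3e$ on $\Lambda\cap\partial\Omega$ for some $e>0$. Let $\vartheta\geq0$ be smooth, equal to $1$ on $(-\infty,e]$ and to $0$ on $[2e,\infty)$.

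For small $\tau$ and $\delta$, the Casimir $\vartheta(F_\eps)$ vanishes near the points with $y\in\partial\Omega$ in the set
\[\mathcal C=\{q\leq2\tau,\ |w|\leq\delta,\ |\eps|\leq\delta\}.\]
So $\vartheta(F_\eps)$ and $\vartheta(F_\eps)Y_\eps$ extend smoothly by zero from $\{y\in\Omega\}$ to $\mathcal C$.

Finitely many of the sets $\{y\in\Omega\mid F<e/2\}$ cover $\Lambda\cap\{1\leq r\leq2\}$. Add up the corresponding objects and decrease $\tau$ and $\delta$. We obtain on $\mathcal C$ invariant Casimirs $\chi_\eps\geq0$ and relative vector fields $U_\eps$, supported in $\{1/2<r<4\}$, with $U_\eps$ flat along $\eps=0$ and
\[\dif_{\pi_\eps}U_\eps=\chi_\eps\gamma_\eps,\qquad\chi_\eps\geq1\ \text{ on }\{1\leq r\leq2\}.\]

\step2 We sum over $\eps=2^{-n}\leq\delta$:
\[\chi=\sum\nolimits_\eps\chi_\eps\circ m_\eps^{-1},\qquad U=\sum\nolimits_\eps\eps\,(m_\eps)_*U_\eps .\]
These are defined on $\{q\leq2\tau,\ |w|\leq\delta\}$. At each point only the terms with $r/4<\eps<2r$ contribute. The function $\chi$ is a Casimir of $\pi$, and $\dif_\pi U=\chi\gamma$. For small $r$ we have $\chi\geq1$, and the derivatives of $\chi$ of order $k$ are $O(r^{-k})$. All derivatives of $U$ are $O(r^n)$ for every $n$. Thus $U/\chi$ is a relative primitive of $\gamma$ with the same decay as $U$.

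Multiply $U/\chi$ by a function of $q$ that equals $1$ for $q\leq\tau$ and $0$ for $q\geq3\tau/2$. The result extends by zero to the required field $Y'$.
\end{proof}

\subsection{The flow towards the skeleton}

\begin{proof}[Proof of Proposition \ref{P:exact}]
Put $\beta=\gamma-\dif_\pi Y'$. This is a relative cocycle, flat along $Z$ and zero on $\{q<\tau\}$. We need a relative primitive of $\beta$ that is flat along $Z$.

On $M\setminus Z$, let $\sigma$ be the invariant 1-form whose value at $(y,w)$ is $\dif y_b$ with $b=-\nu/r^2$. Put
\[W=\pi^\sharp\sigma,\qquad W_0=\pi_0^\sharp\sigma=[\nu,y]/r^2 .\]
Up to reparametrization, $W_0$ is the gradient field used in \cite{MZ1}. The computation in Step 1 is the usual one for the norm of the moment map \cite{Ne}.

\step1 For $b\in\mathfrak p$, the operator $\ad b$ is symmetric and $\langle[b,y],y\rangle=-\langle b,\nu\rangle$. It follows that
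\[W_0(r)=-qr,\qquad W_0(q)=-\frac4{r^8}\Big(r^2\,|[\nu,y]|^2-\langle[\nu,y],y\rangle^2\Big)\leq0 .\]
If $q\neq0$ and $W_0(q)=0$, then $[\nu,y]$ is a nonzero multiple of $y$, so $y$ is nilpotent. The nilpotent unit vectors form a compact set disjoint from $\Lambda$. After decreasing $\tau$, we thus have $W_0(q)<0$ on $\{q=\tau\}$.

Since $W-W_0$ is flat along $Z$, there is $r_0>0$ such that on $D=\{r\leq r_0,\ |w|\leq r_0\}$:
\begin{align*}
&W(q)<0&&\text{where }q=\tau,\\
&W(r)\leq-\tau r/2\quad\text{and}\quad|W(w)|\leq\tau r/2&&\text{where }q\geq\tau .
\end{align*}
Multiply $\sigma$ by an invariant cutoff function with values in $[0,1]$, supported in the interior of $D$ and equal to $1$ on $\frac12D$. The flow $x\mapsto x_t$ is now complete, and it never leaves $\{q<\tau\}$ in positive time. If $x\in\frac14D$ and $q(x_t)\geq\tau$, then $q\geq\tau$ along the whole trajectory up to time $t$. By the inequalities above, the trajectory stays in $\frac12D$ up to that time, and
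\begin{equation}\label{E:decay}
r(x_t)\leq e^{-\tau t/2}\,r(x).
\end{equation}

\step2 Use polar coordinates $(r,y/r,w)$, in which $D$ becomes a compact manifold with corners. The coefficients of $\sigma=\sum\sigma_i\dif x^i$ are smooth up to $r=0$. So are the vector fields $X_{x^k}$, because they vanish along $Z$. Hence the same holds for $W$ and for the coefficients of
\[[\sigma,\dif x^k]_\pi=\sum\nolimits_i\big(\sigma_i\,\dif\pi^{ik}-X_{x^k}(\sigma_i)\,\dif x^i\big).\]
Therefore $\Phi_t$ is a smooth flow on a trivial vector bundle over this compact manifold. By Gronwall's inequality, its derivatives of order at most $k$ are $O(e^{C_kt})$ for some constant $C_k$.

Let $x\in\frac14D$. If $q(x_t)<\tau$, then $\Phi_t^*\beta$ and $\Phi_t^*i_\sigma\beta$ vanish near $x$. Otherwise, \eqref{E:decay} and the flatness of $\beta$ bound their derivatives of order at most $k$ at $x$ by
\[C_{k,n}\,e^{(C_k-n\tau/2)t}\,r(x)^n,\qquad\text{for every }n .\]
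Taking $n$ large, we see that $\Phi_t^*\beta\to0$ and that
\[Y''=-\int_0^\infty\Phi_t^*\,i_\sigma\beta\,\dif t\]
converges with all derivatives. The limit is relative and flat at $r=0$, so it is smooth on $M$ and flat along $Z$. By \eqref{E:cartan}, $\dif_\pi Y''=\beta$. Take $Y=Y'+Y''$.
\end{proof}

\section{The proofs of Theorems \ref{T1}, \ref{T2} and \ref{T3}}

We return to the notation of the introduction, so $\s=\g$, $\z=0$ and $K$ is connected. In Subsection \ref{ss:crit} we deduce the two criteria from Theorem \ref{T4}. In Subsection \ref{ss:list} we determine when (B) is redundant.

\subsection{The criteria}\label{ss:crit}

The following is a simple case of the rigidity of Hamiltonian actions \cite{MMZ}.

\begin{lemma}\label{L:unique}
If $\kk$ is semisimple, then every moment map $\mu$ of $\pi_0$ is carried to $(y_a)$ by a germ of a Poisson diffeomorphism.
\end{lemma}
\begin{proof}
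The moment maps $\mu^t=t^{-1}\mu\circ m_t$ form a smooth path from $(y_a)$ to $\mu$. Together they define an action of $K$ near $\{0\}\times[0,1]$ in $M\times[0,1]$. The derivative $\partial_t\mu^t$ is a 1-cocycle of $\kk$ with values in the smooth functions on an invariant neighborhood. Whitehead's lemma holds for this module, by averaging over the compact universal cover of $K$. So $\partial_t\mu_a^t=\{\mu^t_a,h_t\}$ for a smooth family $h_t$. The Hamiltonian flow $\psi_t$ of $h_t$ fixes $0$ and satisfies $\mu^t_a\circ\psi_t=y_a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
If (R) and (B) hold, put $\pi$ in normal form and apply Theorem \ref{T4}(a). Conversely, suppose that $\pi$ is linearizable. Composing with a linear automorphism, we may assume that the linearization is tangent to the identity. Then (R) is clear and (B) follows from Lemma \ref{L:lin}. The last assertion follows from Lemmas \ref{L:unique} and \ref{L:lin}.
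\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Here $\kk$ is semisimple, so we may put $\pi$ in normal form. Along $M^T$, the tangent bundle of $M$ is the sum of $TM^T$ and the nontrivial weight spaces of $T$, which have total dimension $2d$. By invariance $\pi$ splits accordingly, and its first component is $\pi^T$. If $\pi^T=0$, then Theorem \ref{T4}(c) applies. Conversely, if $\pi$ is linearizable, then by Lemma \ref{L:unique} it is so equivariantly, and $\pi_0^T=0$.
\end{proof}

\subsection{When the rank condition suffices}\label{ss:list}

The simple real Lie algebras with one conjugacy class of Cartan subalgebras are the compact ones, the complex ones, $\spl_n(\mathbb H)$, $\mathfrak{so}(2n+1,1)$ and $\mathfrak e_{6(-26)}$ \cite{Su}. For every other simple Lie algebra, the maximally compact Cartan subalgebra has a noncompact imaginary root \cite[Chapter VI]{Kn}.

\begin{proof}[Proof of Theorem \ref{T2}]
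\step1 Sufficiency. By \cite{MoZ} and Theorem \ref{T4}(b), it is enough to show that $(\g,K)$ is period-free. This can be checked on each simple ideal, and Lemma \ref{L:pf} leaves only $\spl_{2n+1}(\R)$.

In that case, the stabilizer in $O(2n+1)$ of a normal matrix is of the form $\prod O(m_i)\times\prod U(n_k)$. It fixes no nonzero vector of $\kk'=\bigoplus\mathfrak{so}(m_i)\oplus\bigoplus\mathfrak{su}(n_k)$. Since $O(2n+1)=\{\pm1\}\times SO(2n+1)$ and $-1$ acts trivially, the same holds for $K_\eta$.

\step2 Suppose now that some simple ideal is not in the list. Let $\alpha$ be a noncompact imaginary root of this ideal with respect to $\h=\g^T$. Let $\eta\in\ker\alpha$ be generic; it is nonzero because $\g\not\simeq\spl_2(\R)$. Then $\s'\simeq\spl_2(\R)$, and we let $a$ span $\kk'$. We claim that $K_\eta$ fixes $a$.

Otherwise some element of $K_\eta$ sends $a$ to $-a$. It fixes $\cf=\ker\alpha$, so it acts on the Lie algebra $\mathfrak t$ of $T$ as a reflection. As $K$ is connected, some root of $\kk$ is then proportional to $\alpha|_{\mathfrak t}$. The roots of $\kk$ are the restrictions of the compact imaginary roots and of the complex roots. So there is a complex root $\beta$ with $\beta+\theta\beta=2c\alpha$ and $c\neq0$.

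The ideal has an imaginary root, so its complexification is simple. It has a complex root, so $\theta$ acts by a nontrivial diagram automorphism, and all its roots have the same length. From $\langle\beta,\alpha\rangle=c\langle\alpha,\alpha\rangle$ we get $c=\pm\frac12$. Thus $\beta+\theta\beta$ is a root. For a diagram involution this happens only in type $A_{2n}$, and then the ideal is $\spl_{2n+1}(\R)$. This contradiction proves the claim.

\step3 We construct an example. Let $G$ be the adjoint group and $L$ the centralizer of $\eta$. By the real slice theorem \cite{Lu}, there are a $G$-invariant neighborhood $U$ of $\eta$ that fibers equivariantly over $G/L$, and a smooth invariant function $\chi$ on $\g$, supported in $U$ and equal to $1$ near $\eta$. Taking $U$ small, we may assume that some nonconstant homogeneous invariant polynomial $p$ satisfies $\frac12<p/p(\eta)<2$ on $U$. Then the sets $4^{-n}U$ are pairwise disjoint.

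The space $G/L$ fibers $K$-equivariantly over $K/K_\eta$ \cite{Mo}. By Step 2 we obtain a $K$-equivariant map $v:U\to K\cdot a$ with $v(\eta)=a$. Let $\omega$ be the symplectic form of the orbit $K\cdot a$ for which $\kappa(b,\cdot)$ is the Hamiltonian of $b\in\kk$. Put $\chi_n(y)=\chi(4^ny)$ and $v_n(y)=v(4^ny)$. If $t_n>0$ decreases fast enough, then
\[B=\sum\nolimits_nt_n\,\chi_n\,v_n^*\omega\qquad\text{and}\qquad\mu_b=y_b+\sum\nolimits_nt_n\,\chi_n\,\kappa(b,v_n)\]
are smooth, and both sums are flat at $0$.

The form $B$ is closed on each leaf of $\pi_0$. Adding it to the leafwise symplectic forms gives a smooth Poisson structure $\pi$ near $0$, with the same leaves as $\pi_0$ and with $\pi-\pi_0$ flat at $0$. So $\pi$ satisfies (R), and $\mu$ is a moment map for $\pi$.

Near $x_n=4^{-n}\eta$ the form $B$ is closed, so the isotropy Lie algebra of $\pi$ at $x_n$ is still $\lf$. Thus $x_n\in M^a$ is an $\spl_2$-point. The function $\kappa(a,\cdot)$ on $K\cdot a$ is critical at $a$, and therefore
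\[\dif_{x_n}\mu_a=\dif y_a\in[\g_{x_n},\g_{x_n}],\qquad\mu_a(x_n)=t_n\kappa(a,a)\neq0 .\]
Hence $\dif_{x_n}(\mu_a^2)$ is nonzero on the vector $a\in T_{x_n}M^a$. The differential of a formal Casimir lies in the center $\cf$ of $\g_{x_n}$, so it vanishes on this vector. Thus $\mu_a$ is not odd at $x_n$, and $\mu$ is not balanced. By Theorem \ref{T1}, $\pi$ is not linearizable.
\end{proof}

\end{document}
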